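\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\be}{\mathbf e}
\newcommand{\bE}{\mathbf E}
\newcommand{\bh}{\mathbf h}
\newcommand{\bj}{\mathbf j}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\res}{\mathbin{\llcorner}}

\title[Regularity of Griffith minimizers]{Regularity of Griffith minimizers in every dimension:\\ excess decay and $L^p$ estimates for the strain}
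\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the crack of a local minimizer of the Griffith energy in $\R^N$ is a $C^{1,\alpha}$ hypersurface outside a closed set of dimension less than $N-1$, and that the strain is integrable with an exponent larger than $2$. The result holds for every $N\ge2$, every Hooke law and every elliptic, possibly anisotropic, surface energy. No topological assumption is made on the crack. The proof adapts the truncation of the excess measure and the harmonic approximation which De Lellis and Spadaro developed for area minimizing currents. Since a crack may have holes, the excess measure is signed here, and the main point is to control its negative part.
\end{abstract}

\maketitle

\section{Foreword: partial regularity of brittle fractures}

Let $\Omega\subset\R^N$ be open and bounded, with $N=m+1\geq 2$. The Griffith energy of a displacement $u\in GSBD^2(\Omega)$ in a Borel set $U$ is
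\[
\cG(u;U):=\int_U W(e(u))\,dx+\int_{J_u\cap U}\phi(\nu_u)\,d\cH^m .
\]
Here $e(u)$ is the symmetric gradient, $J_u$ the jump set and $\nu_u$ its normal, see \cite{DM}. The function $W$ is a positive definite quadratic form on symmetric matrices. The function $\phi$ is a norm, of class $C^2$ away from the origin, such that $D^2\phi(\nu)$ is positive definite on $\nu^\perp$ for every unit vector $\nu$. We call $u$ a \emph{minimizer} if $\cG(u;\Omega)\le\cG(v;\Omega)$ for all $v\in GSBD^2(\Omega)$ with $\{u\ne v\}\Subset\Omega$. Its \emph{crack} $K$ is the support in $\Omega$ of $\cH^m\res J_u$. We prove the following.

\begin{theorem}\label{t:main}
There is $\delta=\delta(N,W,\phi)>0$ with the following property. If $u$ is a minimizer, then $K$ is a $C^{1,1/4}$ hypersurface outside a relatively closed set $\Sing(u)$ of Hausdorff dimension at most $N-1-\delta$, and $e(u)\in L^{2+\delta}_{\rm loc}(\Omega)$.
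\end{theorem}

The energy $\cG$ comes from the theory of fracture of Francfort and Marigo \cite{FM}. Minimizers of the Dirichlet problem were obtained in \cite{CC1}, and the jump set of a minimizer is essentially closed by \cite{CFI,CCI,FLS2}.

The scalar analogue of $\cG$, with $\phi$ the Euclidean norm, is the Mumford--Shah functional, for which the conclusions of Theorem~\ref{t:main} are known. Regularity almost everywhere is due to Ambrosio, Fusco and Pallara and, in the plane, to David, see \cite{AFP,Da}. For the dimension bound see \cite{Da,Ri}. The higher integrability is due to De Lellis and Focardi \cite{DF} in the plane and to De Philippis and Figalli \cite{DPF} in general.

For the Griffith energy, again with Euclidean $\phi$, Babadjian, Iurlano and Lemenant \cite{BIL} proved partial regularity of connected cracks in the plane. In that setting Labourie and Lemenant \cite{LL1} added the dimension bound and the higher integrability. In \cite{LL2} they proved an $\eps$-regularity theorem in all dimensions, for cracks which are assumed to separate a ball. Friedrich, Labourie and Stinson \cite{FLS1} removed the topological assumptions when $N=2$. These are the closest results known to us. To our knowledge, partial regularity of general minimizers has remained open for $N\ge3$, in particular in the physical dimension.

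The obstruction is that a flat crack may have holes. In the scalar case they are filled with a level set of $u$, whose area is controlled by the coarea formula. No such formula is available for the symmetric gradient.

\subsection{A blow-up proof in outline}
We never estimate the holes directly. Suppose that $K$ is close to a horizontal plane and that the rigid motions which approximate $u$ on its two sides are far apart. Consider the surface energy above a subset of the plane, minus the area of that subset. This is a signed measure $\be$.

On a cube above which $K$ is flat, a lower semicontinuity theorem shows that the negative part of $\be$ is compensated, up to a small multiple of the volume of the cube. Such an error would be useless on the whole domain, since it is not small compared with the excess. We therefore use this bound only on the cubes selected by a stopping time argument, whose total volume is controlled by the excess. We obtain two Lipschitz graphs which enclose $K$ and coincide with it outside a bad set. Moreover $\be$ is, in a weak sense, \emph{positive} on the bad set.

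We then normalize the graphs and the displacement by the square root of the excess and pass to the limit. A single comparison shows that the bad set is negligible, that the convergence is strong, and that the limits solve linear equations with constant coefficients. Excess decay follows.

\subsection{What is borrowed and what is new}
The scheme is that of De Lellis and Spadaro \cite{DS}. They truncate the maximal function of the excess measure of a current, and then show by compactness and patching that the bad set carries a vanishing fraction of the energy. Their harmonic approximation needs no monotonicity formula, which is why it can accommodate an anisotropic $\phi$.

The normalized jump and the use of stopping times for cracks go back to David \cite{Da} and appear for the Griffith energy in \cite{LL2,FLS1}. The passage from porosity to higher integrability follows the idea of \cite{DPF}. The compactness theorems of Chambolle and Crismale \cite{CC1,CC2} are essential tools. The new ingredients are the Lipschitz approximation for a signed excess (Proposition~\ref{p:lip}) and the joint blow-up of crack and displacement which it permits (Theorem~\ref{t:harm}). We consider only interior regularity of exact minimizers, and our $\delta$ is not explicit.

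\section{Introduction}

\subsection{The $\eps$-regularity theorem}
Constants $c,C>0$ depend only on $N,W,\phi$ unless otherwise stated. A \emph{rigid motion} is an affine map with skew-symmetric gradient. We write $a_D$ for the orthogonal projection of $u$ in $L^2(D)$ onto the rigid motions. A \emph{triple} $(x,r,\nu)$ consists of a point $x\in K$, a radius with $B_r(x)\subset\Omega$, and a unit vector.

\begin{definition}[Height and opening]
The height of a triple is
\[
\bh(x,r,\nu):=r^{-1}\sup\{|\langle y-x,\nu\rangle|: y\in K\cap B_r(x)\}.
\]
If $\bh(x,r,\nu)\le\frac18$, we set $D^\pm:=B_{r/4}(x\pm\frac r2\nu)$ and define the opening
\[
\bj(x,r,\nu):=r^{-1/2}\min_{\overline B_r(x)}|a_{D^+}-a_{D^-}| .
\]
\end{definition}

\begin{theorem}[$\eps$-regularity]\label{t:eps}
There are $\eps_0\in(0,\frac18)$ and $c_0>0$ with the following property. Let $u$ be a minimizer with $\bh(x,r,\nu)\le\eps_0$ and $\bj(x,r,\nu)\ge\eps_0^{-1}$. Then $K$ coincides in $B_{c_0r}(x)$ with the graph of a $C^{1,1/4}$ function over $x+\nu^\perp$, and
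\begin{equation}\label{e:morrey}
\int_{B_s(y)}|e(u)|^2\le s^m\Big(\frac{s}{c_0r}\Big)^{1/2}\qquad\text{for all } y\in K\cap B_{c_0r}(x),\ s\le c_0r .
\end{equation}
\end{theorem}

\subsection{A priori $L^p$ estimate}
Let $\Sing(u)$ be the set of points of $K$ near which $K$ is not a $C^{1,1/4}$ hypersurface. By scaling, Theorem~\ref{t:main} follows from the next statement.

\begin{theorem}[Strain $L^p$ estimate]\label{t:Lp}
There are $\delta,C>0$ such that every minimizer in $B_4$ satisfies, for $0<r\le1$,
\[
\int_{B_{1/2}}|e(u)|^{2+\delta}\le C,\qquad \big|\{x:\dist(x,\Sing(u)\cap B_1)<r\}\big|\le Cr^{1+\delta}.
\]
\end{theorem}

\subsection{Known results}
Besides standard properties of $GSBD^2$ \cite{DM} and of rectifiable sets \cite{AFP}, we use the following.

\smallskip
\noindent\textbf{(T1) Density bounds.} For a minimizer $\cH^m(K\triangle J_u)=0$, and
\[
\cH^m(K\cap B_r(x))\ge c\,r^m\qquad\text{if }x\in K\text{ and }B_r(x)\subset\Omega .
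\]
This is proved in \cite{CCI} for Euclidean $\phi$, and in \cite{FLS2} for a class of quasiminimizers which covers every norm $\phi$. Replacing $u$ by $0$ in slightly smaller sets gives $\cG(u;D)\le C(\operatorname{diam}D)^m$ for every convex open $D\subset\Omega$. In $\Omega\setminus K$ the map $u$ is a smooth solution of the system of linear elasticity. We write $\nu_K$ for $\nu_u$.

\smallskip
\noindent\textbf{(T2) Compactness} \cite[Theorem 1.1]{CC1}. Let $v_k\in GSBD^2(V)$, with $V$ open and bounded, and let $\int|e(v_k)|^2+\cH^m(J_{v_k})$ be bounded. Along a subsequence, $A:=\{|v_k|\to\infty\}$ has finite perimeter in $V$, the maps $v_k$ converge a.e.\ in $V\setminus A$, and $\cH^m(V\cap\partial^*A)\le\liminf_k\cH^m(J_{v_k})$.

\smallskip
\noindent\textbf{(T3) Compactness up to rigid motions} \cite[Theorem 1.1]{CC2}. Under the same hypotheses there are a subsequence, a Caccioppoli partition $(P_i)$ of $V$, rigid motions $a_k^i$ and $v\in GSBD^2(V)$ such that $v_k-a_k^i\to v$ a.e.\ in $P_i$, and $|a_k^i-a_k^j|\to\infty$ a.e.\ for $i\neq j$.

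\smallskip
\noindent\textbf{(T4) Korn's inequality} \cite{KO}. Let $D$ be bounded and star-shaped with respect to a ball. If $v\in H^1_{\rm loc}(D)$ and $e(v)\in L^2(D)$, then $\|v-a\|_{H^1(D)}\le C\|e(v)\|_{L^2(D)}$ for some rigid motion $a$. The constant depends only on $N$, on the diameter of $D$ and on the radius of the ball.

We often combine (T1), (T4) and the equivalence of norms on rigid motions as follows. Let $u$ be a minimizer and $D\subset\Omega\setminus K$ a convex set of diameter $\ell$. If $D_1,D_2\subset D$ are balls or boxes with inradius comparable to $\ell$, then
\begin{equation}\label{e:korn}
\int_D|u-a_{D_1}|^2\le C\ell^{m+2},\qquad |a_{D_1}-a_{D_2}|\le C\ell^{1/2}\ \text{ within distance $C\ell$ of $D$}.
\end{equation}
Here the constants also depend on the ratios of these lengths.

\subsection{Adapted coordinates and the excess measure}
We write $x=(x',x_N)$, $Q_s:=(-s,s)^m$, $Z_s:=Q_s\times(-s,s)$ and $Z_s^\pm:=Z_s\cap\{\pm x_N>0\}$.

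Given $\nu$, let $\Lambda$ be a linear map which sends $\nu^\perp$ isometrically onto $\R^m\times\{0\}$ and $D\phi(\nu)$ to $\phi(\nu)e_N$. Then $(\Lambda y)_N=\langle y,\nu\rangle$ and $|\det \Lambda|=1$. These maps form a compact set. Fix $R$ and $\kappa\le\frac18$ such that $\Lambda^{-1}Z_4\subset B_R$ and $\Lambda B_{\kappa R}\subset Z_1$ for all of them. In particular $\kappa R\le 1$.

The \emph{normalization} of $u$ at $(x,r,\nu)$ is
\[
\tilde u(y):=(r/R)^{-1/2}\Lambda^{-T}u\big(x+\tfrac rR\Lambda^{-1}y\big),\qquad y\in Z_4 .
\]
It minimizes the Griffith energy with integrands
\[
\tilde W(\xi)=W(\Lambda^T\xi \Lambda)/\phi(\nu),\qquad \tilde\phi(\eta)=\phi(\Lambda^T\eta)/\phi(\nu).
\]
A minimizer in $Z_4$ of any of these energies is called \emph{normalized}. For normalized minimizers (T1) and \eqref{e:korn} hold with uniform constants. The integrands form a compact family, in $C^2$ of the unit sphere, and satisfy $\tilde\phi(e_N)=1$ and $D\tilde\phi(e_N)=e_N$. Hence
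\begin{gather}
|\eta_N|+c|\eta'|^2\le\tilde\phi(\eta)\le|\eta_N|+C|\eta'|^2\qquad\text{for }|\eta|=1,\label{e:ell}\\
c\min\{|p|,|p|^2\}\le\tilde\phi(-p,1)-1\le C|p|^2\qquad\text{for }p\in\R^m.\label{e:ell2}
\end{gather}

\begin{definition}[Excess measure]
For a normalized minimizer and a Borel set $A\subset Q_4$ we set
\[
\be(A):=\int_{K\cap(A\times\R)}\tilde\phi(\nu_K)\,d\cH^m-|A| .
\]
The positive part and the total variation of this signed measure are $\be^+$ and $|\be|$.
\end{definition}

For a sequence $u_k$ we use the symbols $K_k,\be_k,W_k,\phi_k,\cG_k$.

\begin{assumption}\label{a:open}
The $u_k$ are normalized minimizers with $0\in K_k\subset\{|x_N|\le1\}$. There are rigid motions $a_k^\pm$ such that $u_k-a_k^\pm$ is bounded in $L^2(Q_4\times\pm(1,4))$ and $\inf_{Z_4}|a_k^+-a_k^-|\to\infty$.
\end{assumption}

By \eqref{e:korn}, this holds for the normalizations at any sequence of triples with $\bh\le\kappa/4$ and $\bj\to\infty$.

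\section{Lipschitz approximation}

We fix $\lambda:=1/(4\sqrt m)$ and $\beta:=\lambda/4$. The main result of this section is the following.

\begin{proposition}[Lipschitz approximation]\label{p:lip}
Let Assumption~\ref{a:open} hold and let $\limsup_k\be_k(Q_4)\le0$. Then $K_k\to Q_4\times\{0\}$ locally in the Hausdorff sense. For large $k$ there are Borel sets $X_k\subset Q_4$ and $\lambda$-Lipschitz functions $f_k^-\le f_k^+$ on $Q_2$, converging uniformly to $0$, with the following properties. Set $G_k:=Q_2\setminus X_k$ and $b_k:=|X_k\cap Q_{5/2}|$.
\begin{itemize}
\item[(i)] Above $Q_2$ the crack $K_k$ lies between the graphs of $f_k^-$ and $f_k^+$. Above $G_k$ it coincides with both.
\item[(ii)] We have $b_k\le C\be_k^+(Q_4)$, $|\be_k|(X_k\cap Q_2)\le Cb_k$ and
\[
\cH^m\big(K_k\cap((X_k\cap Q_{1/2})\times\R)\big)\le C|X_k\cap Q_1| .
\]
\item[(iii)] For every nonnegative $\psi\in C_c(Q_2)$,
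\[
\int_{X_k}\psi\,d\be_k\ge c\int_{X_k}\psi\,dx'-o(1)\,b_k .
\]
\item[(iv)] $|X_k\cap Q_1|+\int_{G_k\cap Q_1}|\nabla f_k^+|^2\to0$.
\end{itemize}
\end{proposition}

\subsection{A lower bound for the area}

\begin{lemma}\label{l:area}
Let $U\subset\R^m$ be open and bounded. Let $v_k\in GSBD^2(U\times(-2,2))$ have $\int|e(v_k)|^2+\cH^m(J_{v_k})$ bounded. Suppose that there are rigid motions $a_k^\pm$ such that $v_k-a_k^\pm$ is bounded in $L^2(U\times\pm(1,2))$ and $\inf_{U\times(-2,2)}|a_k^+-a_k^-|\to\infty$. Then
\begin{equation}\label{e:area}
\liminf_k\int_{J_{v_k}}|(\nu_{v_k})_N|\,d\cH^m\ge|U| .
\end{equation}
Suppose also that $U$ is connected and $\limsup_k\int_{J_{v_k}}\phi_k(\nu_{v_k})\,d\cH^m\le|U|$, where the $\phi_k$ satisfy \eqref{e:ell}. Then $\int_{J_{v_k}}|\nu_{v_k}'|^2\,d\cH^m\to0$ and, along a subsequence,
\[
\cH^m\res J_{v_k}\rightharpoonup\cH^m\res(U\times\{t\})\qquad\text{for some }t\in[-1,1].
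\]
\end{lemma}

If the $v_k$ are minimizers with uniform constants in (T1), the last conclusion and the lower density bound imply that their cracks converge to $U\times\{t\}$ locally in the Hausdorff sense.

\begin{proof}
Pass to a subsequence attaining the lower limit in \eqref{e:area}, and apply (T2) to $v_k-a_k^-$. By Fatou's lemma, up to null sets, $A$ contains $U\times(1,2)$ and is disjoint from $U\times(-2,-1)$.

We can apply (T2) again to any further subsequence, in any open subset $V$, and after the change of variables $v\mapsto Mv(M^T\cdot)$ with $M$ invertible. The set of divergence is always the image of $A\cap V$, because the sequence converges a.e.\ outside $A$. The area formula gives
\begin{equation}\label{e:lsc}
\int_{V\cap\partial^*A}|M\nu_A|\,d\cH^m\le\liminf_k\int_{V\cap J_{v_k}}|M\nu_{v_k}|\,d\cH^m .
\end{equation}
Since the areas are bounded, \eqref{e:lsc} extends by continuity to all matrices $M$. Take $M=e_N\otimes e_N$ and $V=U\times(-2,2)$. The left side is the total variation of $\partial_N\mathbf 1_A$, which is at least $|U|$. This proves \eqref{e:area}.

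Under the additional hypotheses, \eqref{e:area} and \eqref{e:ell} give $\int|\nu_{v_k}'|^2\to0$ and $\cH^m(J_{v_k})\to|U|$. Taking for $M$ the horizontal projection, we find that $\mathbf 1_A$ depends only on $x_N$. So $\partial^*A$ contains $U\times\{t\}$ for some $t\in[-1,1]$. By \eqref{e:lsc} with $M=\mathrm{Id}$, any weak limit of $\cH^m\res J_{v_k}$ dominates $\cH^m\res(U\times\{t\})$. Its mass is at most $|U|$, so the two measures agree.
\end{proof}

\subsection{Flat cubes}
Let $u$ be a normalized minimizer with $K\subset\{|x_N|\le1\}$. Let $\cD$ be the family of half-open dyadic cubes $L\subset[-3,3)^m$ with side $\ell(L)\le\frac14$. We write $sL$ for the concentric dilate of $L$. We call $L$ \emph{flat} if $K$ meets $L\times\R$ and there is $t_L$ such that
\[
|y_N-t_L|\le\beta\ell(L)\qquad\text{for all }y\in K\cap(3L\times\R).
\]
For a flat cube of side $\ell$ we put $D_L^\pm:=\operatorname{int}(3L)\times(t_L\pm(\ell/2,\ell))$ and
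\[
j(L):=\inf\big\{|a_{D_L^+}(y)-a_{D_L^-}(y)|:\ y'\in3L,\ |y_N-t_L|\le\ell\big\}.
\]

\begin{lemma}\label{l:cubes}
There is $\delta_0>0$, and for each $\eta>0$ there is $J(\eta)$, with the following property. Let $P\in\cD$ be flat with $j(P)\ge J(\eta)$, and let $L$ be a child of $P$. Then:
\begin{itemize}
\item[(a)] $\be(L)\ge-\eta|L|$ and $\cH^m(K\cap(L\times\R))+|\be|(L)\le C|L|$;
\item[(b)] if $\be(5L)\le\delta_0|5L|$, then $L$ is flat and $j(L)\ge j(P)-C\ell(P)^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\ell=\ell(L)$ and note that $5L\subset3P$. Above $3P$ the crack lies in $\{|x_N-t_P|\le2\beta\ell\}$. The second part of (a) thus follows from (T1).

Let $x_L$ be the center of $L$ and $v(y):=\ell^{-1/2}u((x_L,t_P)+\ell y)$. This rescaling multiplies differences of rigid motions by $\ell^{-1/2}\ge1$. By (T1) and \eqref{e:korn}, any sequence of such maps with $j(P)\to\infty$ satisfies the hypotheses of Lemma~\ref{l:area}, both for $U=(-\frac12,\frac12)^m$ and for $U=(-\frac52,\frac52)^m$.

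If the first part of (a) failed for arbitrarily large $j(P)$, we would contradict \eqref{e:area} in the smaller cube. If the flatness in (b) failed along a sequence with $\delta_0\to0$ and $j(P)\to\infty$, we would contradict the local Hausdorff convergence to a horizontal plane in the larger cube.

Finally, when $L$ is flat we have $|t_L-t_P|\le3\beta\ell\le\ell/4$. Hence $D_L^\pm$ and $D_P^\pm$ lie in the box $\operatorname{int}(3P)\times(t_P\pm(\ell/4,2\ell))$, which does not meet $K$. The bound on $j(L)$ follows from \eqref{e:korn}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:lip}}
\textit{Step 1. Large cubes.} Apply Lemma~\ref{l:area} with $U=Q_4$. Since $0\in K_k$, every subsequential limit plane is $\{x_N=0\}$. We obtain the Hausdorff convergence. We also obtain $\be_k\rightharpoonup0$, and $\be_k(M)\to0$ for each fixed cube $M\Subset Q_4$.

For large $k$ all cubes $P\in\cD$ of side $\frac14$ are flat, with $t_P=0$. By \eqref{e:korn} in the boxes $Q_{7/2}\times\pm(\frac1{16},2)$, the minimum of $j(P)$ over these cubes tends to $\infty$.

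\smallskip
\textit{Step 2. Stopping time.} Call a dyadic cube $M\subset Q_4$ \emph{heavy} if $\be_k(M)>\delta_0|M|$. Call $L\in\cD$ \emph{stopped} if $5L$ contains a heavy cube of side $\ell(L)$. Let $\cW_k$ be the family of maximal stopped cubes and $X_k$ their union. By Step 1, the largest side $\ell_k$ of a stopped cube tends to $0$.

Call $L\in\cD$ \emph{free} if it is not contained in a stopped cube. A free cube satisfies $\be_k(5L)\le\delta_0|5L|$. We apply Lemma~\ref{l:cubes}(b) inductively; the losses $C\ell(P)^{1/2}$ are summable along each chain of ancestors. Thus, for large $k$, all free cubes are flat, and the infimum of $j$ over them tends to $\infty$. The parent of a cube of $\cW_k$ is free. Therefore there are $\eta_k\to0$ such that
\begin{equation}\label{e:stopped}
\be_k(L)\ge-\eta_k|L|,\qquad \cH^m(K_k\cap(L\times\R))+|\be_k|(L)\le C|L|\qquad\text{for }L\in\cW_k .
\end{equation}

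\smallskip
\textit{Step 3. The two graphs.} Let $z'\in[-3,3)^m\setminus X_k$. All cubes of $\cD$ which contain $z'$ are flat. The corresponding numbers $t_L$ converge to a limit $f(z')$, and $(z',f(z'))\in K_k$ because $K_k$ is closed.

Let $\gamma_k\to0$ be the supremum of $|y_N|$ on the part of $K_k$ above $[-3,3]^m$. We claim that each point $y$ of that part satisfies
\begin{equation}\label{e:cone}
|y_N-f(z')|\le\lambda|y'-z'| .
\end{equation}
If $0<|y'-z'|_\infty\le\frac14$, take $L\ni z'$ with $\ell(L)/2<|y'-z'|_\infty\le\ell(L)$. Then $y'\in3L$, so the left side is at most $2\beta\ell(L)\le\lambda|y'-z'|$. If $y'=z'$, use arbitrarily small cubes. In the remaining case use $2\gamma_k\le\lambda/4$.

With $z'$ ranging over $[-3,3)^m\setminus X_k$, define
\begin{align*}
f_k^+(x')&:=\min\Big\{\gamma_k,\ \inf_{z'}\big(f(z')+\lambda|x'-z'|\big)\Big\},\\
f_k^-(x')&:=\max\Big\{-\gamma_k,\ \sup_{z'}\big(f(z')-\lambda|x'-z'|\big)\Big\}.
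\end{align*}
By \eqref{e:cone} we have $-\gamma_k\le f_k^-\le f_k^+\le\gamma_k$, and (i) holds. In particular
\begin{equation}\label{e:good}
\be_k\res G_k=\big(\phi_k(-\nabla f_k^+,1)-1\big)\,dx'\res G_k\ \ge\ c|\nabla f_k^+|^2\,dx'\res G_k .
\end{equation}

\smallskip
\textit{Step 4. Packing.} Let $\cW_k^h$ consist of the heavy cubes of $\cW_k$. We claim that
\begin{equation}\label{e:pack}
X_k\cap Q_{5/2}\subset\bigcup_{M\in\cW_k^h}13M .
\end{equation}
Let $L_0\in\cW_k$ meet $Q_{5/2}$. Given $L_i\in\cW_k$, choose a heavy cube $M_i\subset5L_i$ of side $\ell(L_i)$. It is stopped, so it is contained in some $L_{i+1}\in\cW_k$. If $L_{i+1}=M_i$, we stop and set $M=M_i$. Otherwise $\ell(L_{i+1})\ge2\ell(L_i)$ and we continue.

The procedure ends because the sides are at most $\ell_k$. All the cubes lie within distance $C\ell_k$ of $L_0$, so they do belong to $\cD$. In the maximum norm, $L_0$ lies within distance $3\sum_i\ell(L_i)\le6\ell(M)$ of $M$, the sum running up to the last index. This proves \eqref{e:pack}.

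Now $b_k\le13^m\delta_0^{-1}\sum_{M\in\cW^h_k}\be_k(M)\le C\be_k^+(Q_4)$. The rest of (ii) follows from \eqref{e:stopped} and $\ell_k\to0$.

Fix $\psi$ as in (iii). Its oscillation on $13L$ is $o(1)$, uniformly in $L\in\cW_k$. The cubes $L\in\cW_k$ for which $13L$ meets the support of $\psi$ lie in $Q_{5/2}$, so their total volume is at most $b_k$. By \eqref{e:stopped} and \eqref{e:pack},
\begin{align*}
\int_{X_k}\psi\,d\be_k&\ge\sum_{L\in\cW_k}\psi(x_L)\be_k(L)-o(1)b_k\ge\delta_0\sum_{M\in\cW_k^h}\psi(x_M)|M|-o(1)b_k\\
&\ge13^{-m}\delta_0\int_{X_k}\psi\,dx'-o(1)b_k .
\end{align*}
This is (iii). For (iv), take $\psi=1$ on $Q_1$ and combine (iii), \eqref{e:good} and $\int\psi\,d\be_k\to0$. \qed

\section{Patching cracks and displacements}

In this section $u_k$ are normalized minimizers whose integrands converge to $W_\infty$ and $\phi_\infty$. We set $q(p):=\frac12D^2\phi_\infty(e_N)[(p,0),(p,0)]$, which is positive definite. For a scalar function $g$ and a pair of displacements $v=(v^+,v^-)$ let
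\[
\cQ_\rho(g,v):=\int_{Q_\rho}q(\nabla g)+\int_{Z_\rho^+}W_\infty(e(v^+))+\int_{Z_\rho^-}W_\infty(e(v^-)).
\]
We write $e(v)$ for the field equal to $e(v^\pm)$ on $\{\pm x_N>0\}$.

\begin{proposition}[Construction of a competitor]\label{p:patch}
Let $0<\eps_k\le1$. Let $f_k^-\le f_k^+$ be $\lambda$-Lipschitz functions on $Q_2$ which converge uniformly to $0$ and whose graphs enclose $K_k\cap(Q_2\times\R)$. Assume that
\[
\int_{Z_4}|e(u_k)|^2+\int_{Q_2}|\nabla f_k^+|^2+|\be_k|(Q_2)\le C\eps_k^2,\qquad \int_{Q_2}(f_k^+-f_k^-)=o(\eps_k^2).
\]
Then there are a subsequence, $h\in H^1(Q_2)$, $w^\pm\in H^1(Z_2;\R^N)$ and $\rho\in(1,2)$ such that:
\begin{itemize}
\item[(a)] $\eps_k^{-1}\nabla f_k^+\rightharpoonup\nabla h$ in $L^2(Q_2)$ and $\eps_k^{-1}e(u_k)\rightharpoonup e(w)$ in $L^2(Z_2)$;
\item[(b)] $\lim_{s\uparrow\rho}\limsup_k\eps_k^{-2}|\be_k|(Q_\rho\setminus Q_s)=0$;
\item[(c)] if $\eps_k\to0$, $g-h\in C_c^\infty(Q_\rho)$ and $v^\pm-w^\pm\in C_c^\infty(Z_\rho;\R^N)$, then
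\begin{equation}\label{e:upper}
\limsup_k\eps_k^{-2}\Big(\be_k(Q_\rho)+\int_{Z_\rho}W_k(e(u_k))\Big)\le\cQ_\rho(g,v).
\end{equation}
\end{itemize}
If each $f_k^+$ is constant, then \eqref{e:upper} holds with $g=h=0$ even when $\eps_k\equiv1$.
\end{proposition}

\begin{proof}
The domains $\Omega_k^\pm:=\{x'\in Q_2,\ \pm f_k^\pm(x')<\pm x_N<3\}$ do not meet $K_k$. By the choice of $\lambda$, for large $k$ they are star-shaped with respect to $B_{1/4}(\pm2e_N)$. By (T4) there are rigid motions $c_k^\pm$ such that $\eps_k^{-1}(u_k-c_k^\pm)$ is bounded in $H^1(\Omega_k^\pm)$. Extend this map by the reflection $x_N\mapsto2f_k^\pm(x')-x_N$. We obtain $w_k^\pm$, bounded in $H^1(Z_2)$.

Let $m_k$ be the mean of $f_k^+$ and $h_k:=\eps_k^{-1}(f_k^+-m_k)$. Along a subsequence $h_k\to h$ and $w_k^\pm\to w^\pm$, weakly in $H^1$ and strongly in $L^2$. On compact subsets of $Z_2^\pm$ we eventually have $\eps_k^{-1}e(u_k)=e(w_k^\pm)$, and (a) follows.

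We may also assume that the measures
\[
\big(|\nabla w_k^+|^2+|\nabla w_k^-|^2+\eps_k^{-2}|e(u_k)|^2\big)dx+\big(|\nabla h_k|^2dx'+\eps_k^{-2}|\be_k|\big)\otimes\delta_{\{x_N=0\}}
\]
converge weakly in $Z_2$ to a measure $\mu$. Choose $\rho\in(1,2)$ with $\mu(\partial Z_\rho)=0$. This gives (b).

Let $g,v$ be as in (c). Take $\sigma>0$ so small that $g-h$ and $v^\pm-w^\pm$ are supported in $Q_{\rho-2\sigma}$ and $Z_{\rho-2\sigma}$. Set $T_\sigma:=\overline Z_\rho\setminus Z_{\rho-2\sigma}$. Choose cutoff functions $\chi\in C_c^\infty(Z_{\rho-\sigma})$ and $\chi_0\in C_c^\infty(Q_{\rho-\sigma})$, with values in $[0,1]$, which equal $1$ on $Z_{\rho-2\sigma}$ and $Q_{\rho-2\sigma}$ respectively. For $\tau>0$ let $\tilde g$ be Lipschitz with $\|\tilde g-g\|_{H^1(Q_2)}\le\tau$. Define
\[
g_k:=(1-\chi_0)f_k^++\chi_0(m_k+\eps_k\tilde g),\qquad v_k^\pm:=c_k^\pm+\eps_k\big((1-\chi)w_k^\pm+\chi v^\pm\big).
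\]
Note that $g_k\to0$ uniformly. By Fubini's theorem there is $\rho_k\in(\rho-\sigma,\rho)$ such that the wall
\[
Y_k:=\{x'\in\partial Q_{\rho_k},\ f_k^-(x')\le x_N\le f_k^+(x')\}
\]
has $\cH^m(Y_k)=o(\eps_k^2)$.

The competitor $\hat u_k$ equals $u_k$ outside $Z_{\rho_k}$. Inside $Z_{\rho_k}$ it equals $v_k^+$ above the graph of $g_k$ and $v_k^-$ below it. It agrees with $u_k$ near each point of $\partial Z_{\rho_k}\setminus Y_k$. Hence its jump set in $\overline Z_{\rho_k}$ is contained in the union of $Y_k$ and the graph of $g_k$. By minimality,
\begin{equation}\label{e:compare}
\be_k(Q_{\rho_k})+\int_{Z_{\rho_k}}W_k(e(u_k))\le\int_{Q_{\rho_k}}\big(\phi_k(-\nabla g_k,1)-1\big)+\int_{Z_{\rho_k}}W_k(e(\hat u_k))+o(\eps_k^2).
\end{equation}

Divide by $\eps_k^2$. By Taylor's formula and $g_k\to0$, the contribution of $Q_{\rho-2\sigma}$ and $Z_{\rho-2\sigma}$ to the right side converges to $\cQ_{\rho-2\sigma}(\tilde g,v)$. On the remaining shell, \eqref{e:ell2} bounds the two integrands by
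\[
C\big(|\nabla h_k|^2+|\nabla\tilde g|^2\big)+C_\sigma|h_k-\tilde g|^2
\quad\text{and}\quad
\sum_\pm\Big(C\big(|\nabla w_k^\pm|^2+|\nabla w^\pm|^2\big)+C_\sigma|w_k^\pm-w^\pm|^2\Big).
\]
There $g=h$ and $v=w$. By the strong $L^2$ convergence and lower semicontinuity, the upper limit of the shell contribution is at most $C\mu(T_\sigma)+C_\sigma\tau^2$. Replacing $\rho_k$ by $\rho$ on the left of \eqref{e:compare} costs at most $C\mu(T_\sigma)$ in the limit. Letting $\tau\to0$ and then $\sigma\to0$, we obtain \eqref{e:upper}.

If $f_k^+$ is constant, take $\tilde g=0$. Then $g_k=f_k^+$, the surface integral in \eqref{e:compare} vanishes, and the condition $\eps_k\to0$ is not used.
\end{proof}

\section{Harmonic approximation}

Suppose that $(h,w)$ minimizes $\cQ_\rho$ under the perturbations allowed in Proposition~\ref{p:patch}(c). Then $h$ solves an elliptic equation with constant coefficients. Each $w^\pm$ solves the system of elasticity in $Z_\rho^\pm$ with zero traction on $\{x_N=0\}$. This system is coercive by (T4). Linear regularity theory (see for instance \cite[Chapter 4]{McL}) gives, uniformly in our family of integrands,
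\begin{equation}\label{e:linear}
\sup_{Q_{1/2}}\big(|\nabla h|+|\nabla^2h|\big)\le C\|\nabla h\|_{L^2(Q_1)},\qquad \sup_{Z_{1/2}}|e(w)|\le C\|e(w)\|_{L^2(Z_1)} .
\end{equation}

\begin{theorem}[Harmonic approximation]\label{t:harm}
Let Assumption~\ref{a:open} hold, and let $\eps_k\to0$ be positive numbers with
\[
\be_k^+(Q_4)+\int_{Z_4}|e(u_k)|^2\le\eps_k^2 .
\]
Let $X_k,G_k,f_k^+$ be given by Proposition~\ref{p:lip}. Then, along a subsequence,
\[
|X_k\cap Q_1|=o(\eps_k^2),\quad \eps_k^{-1}\mathbf 1_{G_k}\nabla f_k^+\to\nabla h\ \text{ in }L^2(Q_1),\quad \eps_k^{-1}e(u_k)\to e(w)\ \text{ in }L^2(Z_1),
\]
where $|\nabla h|+|\nabla^2h|\le C$ in $Q_{1/2}$ and $|e(w)|\le C$ in $Z_{1/2}$.
\end{theorem}

\begin{proof}
We may assume that the integrands converge. By Proposition~\ref{p:lip}(ii) and \eqref{e:good},
\[
b_k+|\be_k|(Q_2)+\int_{Q_2}|\nabla f_k^+|^2\le C\eps_k^2 .
\]
Moreover $\int_{Q_2}(f_k^+-f_k^-)\le2\gamma_kb_k=o(\eps_k^2)$. So Proposition~\ref{p:patch} applies and provides $h,w,\rho$.

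Let $S_k:=\{x'\in G_k\cap Q_\rho:|\nabla f_k^+|\le\eps_k^{1/2}\}$ and $p_k:=\eps_k^{-1}\mathbf 1_{S_k}\nabla f_k^+$. Since $|Q_\rho\setminus S_k|\to0$, we have $p_k\rightharpoonup\nabla h$ in $L^2(Q_\rho)$. By \eqref{e:good} and Taylor's formula,
\[
\eps_k^{-2}\be_k(G_k\cap Q_\rho)\ge\int_{Q_\rho}q(p_k)+c\,\eps_k^{-2}\int_{(G_k\cap Q_\rho)\setminus S_k}|\nabla f_k^+|^2-o(1).
\]
Next use Proposition~\ref{p:lip}(iii) with $\psi\in C_c(Q_\rho;[0,1])$ equal to $1$ on $Q_s$, where $1<s<\rho$. Letting $s\uparrow\rho$ and using Proposition~\ref{p:patch}(b), we get
\[
\eps_k^{-2}\be_k(X_k\cap Q_\rho)\ge c\,\eps_k^{-2}|X_k\cap Q_1|-o(1).
\]
Thus the quantity on the left of \eqref{e:upper} is, up to $o(1)$, at least
\begin{equation}\label{e:lower}
\int_{Q_\rho}q(p_k)+\int_{Z_\rho}W_\infty\big(\eps_k^{-1}e(u_k)\big)+c\,\eps_k^{-2}\Big(|X_k\cap Q_1|+\int_{(G_k\cap Q_\rho)\setminus S_k}|\nabla f_k^+|^2\Big).
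\end{equation}

By weak lower semicontinuity, the lower limit of the first two terms is at least $\cQ_\rho(h,w)$. Compare with \eqref{e:upper} for $(g,v)=(h,w)$. The last term of \eqref{e:lower} must tend to $0$, and the sum of the first two must tend to $\cQ_\rho(h,w)$. Since $q$ and $W_\infty$ are positive definite, the weak convergences are strong.

Finally, \eqref{e:upper} for general $(g,v)$ gives $\cQ_\rho(h,w)\le\cQ_\rho(g,v)$. The pointwise bounds follow from \eqref{e:linear}.
\end{proof}

The same comparison, without normalization, will start the iteration.

\begin{lemma}\label{l:thin}
Let Assumption~\ref{a:open} hold with $\gamma_k:=\sup_{K_k}|x_N|\to0$. Then, along a subsequence, $\limsup_k\be_k(Q_1)\le0$ and $\limsup_k\int_{Z_s}|e(u_k)|^2\le Cs^N$ for all $s\le\frac12$.
\end{lemma}

\begin{proof}
By (T1) we can apply Proposition~\ref{p:patch} with $\eps_k=1$ and $f_k^\pm=\pm\gamma_k$. Lemma~\ref{l:area} gives $\liminf_k\be_k(U)\ge0$ for every open $U\subset Q_4$. Hence \eqref{e:upper} with $v=w$ forces $\be_k(Q_\rho)\to0$ and $e(u_k)\to e(w)$ in $L^2(Z_\rho)$. The choice $U=Q_\rho\setminus\overline Q_1$ gives the first claim. By \eqref{e:upper} for general $v$, the pair $(0,w)$ is minimizing in the displacement. The second claim follows from \eqref{e:linear}.
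\end{proof}

\section{Excess decay: proof of Theorem~\ref{t:eps}}

We return to the original coordinates.

\begin{definition}[Excess]
The excess of a triple is
\[
\bE(x,r,\nu):=\frac1{r^m}\Big(\int_{B_r(x)}|e(u)|^2+\int_{K\cap B_r(x)}\big(1-\langle\nu_K,\nu\rangle^2\big)d\cH^m+\inf_\Gamma\cH^m\big(K\cap B_r(x)\setminus\Gamma\big)\Big),
\]
where $\Gamma$ ranges over the Borel sets which meet each line parallel to $D\phi(\nu)$ at most once. The triple is \emph{$\eps$-good} if $\bh\le\kappa/4$, $\bE\le\eps$ and $\bj\ge\eps^{-1}$.
\end{definition}

Clearly $\bE(y,s,\nu)\le(r/s)^m\bE(x,r,\nu)$ when $B_s(y)\subset B_r(x)$. In adapted coordinates the vertical projection is injective on $\Gamma$. So the integral of $|(\nu_K)_N|$ over the part of $K\cap\Gamma$ above a set $A$ is at most $|A|$. With \eqref{e:ell}, this shows that the normalization at $(x,r,\nu)$ satisfies
\begin{equation}\label{e:Ee}
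\be^+(Q_4)+\int_{Z_4}|e(\tilde u)|^2\le C\,\bE(x,r,\nu).
\end{equation}

\begin{lemma}\label{l:flat}
For each $\gamma>0$ there is $\eps>0$ such that the following holds if $(x,r,\nu)$ is $\eps$-good. Every point of $K\cap B_{\kappa r}(x)$ is within $\gamma r$ of $x+\nu^\perp$, and every point of $(x+\nu^\perp)\cap B_{\kappa r}(x)$ is within $\gamma r$ of $K$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\eps\to0$. By \eqref{e:Ee}, their normalizations contradict the Hausdorff convergence in Proposition~\ref{p:lip}.
\end{proof}

\begin{proposition}[Decay]\label{p:decay}
There are $\theta\in(0,\kappa)$ and $\eps_1>0$ with the following property. If $(x,r,\nu)$ is $\eps$-good with $\eps\le\eps_1$, then there is an $\eps$-good triple $(x,\theta r,\bar\nu)$ such that
\begin{equation}\label{e:decay}
|\bar\nu-\nu|\le C\bE(x,r,\nu)^{1/2},\qquad \bE(x,\theta r,\bar\nu)\le\theta^{1/2}\bE(x,r,\nu).
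\end{equation}
\end{proposition}

\begin{proof}
Suppose that \eqref{e:decay} cannot be achieved for a sequence of triples $(x_k,r_k,\nu_k)$ with $\bh\le\kappa/4$, $\bj\to\infty$ and excesses $E_k\to0$. Then $E_k>0$, since otherwise $\bar\nu=\nu_k$ would do. By \eqref{e:Ee}, Theorem~\ref{t:harm} applies to the normalizations with $\eps_k^2=CE_k$.

Let $\bar\nu_k$ be the normal, in the original coordinates, which corresponds to the conormal $(-\eps_k\nabla h(0),1)$. Then $|\bar\nu_k-\nu_k|\le CE_k^{1/2}$. In adapted coordinates $D\phi(\bar\nu_k)$ is almost vertical. Hence the $\lambda$-Lipschitz graph of $f_k^+$ is an admissible $\Gamma$ for $\bar\nu_k$.

For small $\theta$, the ball $B_{\theta r_k}(x_k)$ is mapped into $Z_{C\theta}\subset Z_{1/2}$. By Proposition~\ref{p:lip}(i) and (ii),
\[
\theta^m\bE(x_k,\theta r_k,\bar\nu_k)\le C\int_{Z_{C\theta}}|e(u_k)|^2+C\int_{G_k\cap Q_{C\theta}}|\nabla f_k^+-\eps_k\nabla h(0)|^2+C|X_k\cap Q_1| .
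\]
By Theorem~\ref{t:harm}, the right side is at most $C(\theta^{m+1}+o(1))E_k$, with $C$ independent of $\theta$. Fixing $\theta$ with $C\theta<\theta^{1/2}$, we reach a contradiction. This proves \eqref{e:decay}.

It remains to check the height and the opening. Take $\gamma=\kappa\theta/8$ in Lemma~\ref{l:flat}. For small $\eps_1$ we get $\bh(x,\theta r,\bar\nu)\le\gamma/\theta+|\bar\nu-\nu|\le\kappa/4$. For each sign, the convex sets
\[
B_r(x)\cap\{\pm\langle\cdot-x,\nu\rangle>\kappa r/4\},\qquad B_{\kappa r}(x)\cap\{\pm\langle\cdot-x,\nu\rangle>\theta r/8\}
\]
miss $K$ and have a ball of radius $\kappa r/4$ in common. They contain the balls $D^\pm$ of the old and of the new triple respectively. By \eqref{e:korn},
\[
\bj(x,\theta r,\bar\nu)\ge\theta^{-1/2}\big(\bj(x,r,\nu)-C\big)\ge\eps^{-1}
\]
if $\eps_1$ is small.
\end{proof}

\begin{lemma}\label{l:start}
For each $\eps>0$ there are $\theta_0,\eps_0\in(0,\frac18)$ with the following property. If $\bh(x,r,\nu)\le\eps_0$ and $\bj(x,r,\nu)\ge\eps_0^{-1}$, then $(y,\theta_0r,\nu)$ is $\eps$-good for all $y\in K\cap B_{\theta_0r}(x)$.
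\end{lemma}

\begin{proof}
Consider triples $(x_k,r_k,\nu_k)$ with $\bh\to0$ and $\bj\to\infty$, and apply Lemma~\ref{l:thin} to their normalizations $u_k$. By that lemma and \eqref{e:korn}, the maps $2u_k(\cdot/4)$ satisfy the hypotheses of Proposition~\ref{p:lip}. Items (i), (ii) and (iv) of that proposition show that the two surface terms of $\bE(x_k,2\theta_0r_k,\nu_k)$ tend to $0$, if $\theta_0$ is small. Lemma~\ref{l:thin} bounds the remaining term. So, along a subsequence,
\[
\bE(y,\theta_0r_k,\nu_k)\le2^m\bE(x_k,2\theta_0r_k,\nu_k)\le C\theta_0+o(1)\qquad\text{for }y\in K_k\cap B_{\theta_0r_k}(x_k).
\]
Fix $\theta_0$ with $C\theta_0<\eps$. The height of $(y,\theta_0r_k,\nu_k)$ tends to $0$. Its opening tends to $\infty$, by \eqref{e:korn} in $B_{r_k}(x_k)\cap\{\pm\langle\cdot-x_k,\nu_k\rangle>\theta_0r_k/8\}$. Both limits are uniform in $y$. The lemma follows by contradiction.
\end{proof}

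\begin{proof}[Proof of Theorem~\ref{t:eps}]
Let $\gamma=\kappa\theta/20$. Choose $\eps\le\eps_1$ small, in particular so that Lemma~\ref{l:flat} holds with this $\gamma$. Take $\theta_0,\eps_0$ from Lemma~\ref{l:start}, and set $r_j:=\theta^j\theta_0r$ and $c_0:=\kappa\theta_0/8$. Assume $x=0$.

For each $y\in K\cap B_{r_0}$, Proposition~\ref{p:decay} yields $\eps$-good triples $(y,r_j,\nu_j(y))$ with $\nu_0(y)=\nu$ and excess at most $\theta^{j/2}\eps$. The vectors $\nu_j(y)$ converge to some $\nu(y)$, and $|\nu_j(y)-\nu(y)|\le C\eps^{1/2}\theta^{j/4}$. Hence
\begin{equation}\label{e:camp}
\int_{B_s(y)}|e(u)|^2+\int_{K\cap B_s(y)}\big(1-\langle\nu_K,\nu(y)\rangle^2\big)d\cH^m\le C\eps\,s^m(s/r_0)^{1/2}\qquad\text{for }s\le r_0 .
\end{equation}
This implies \eqref{e:morrey}. It also implies that $\nu_K(y)=\pm\nu(y)$ for $\cH^m$-a.e.\ $y$. Compare \eqref{e:camp} on $B_s(y)\subset B_{2s}(z)$, with $s=|y-z|$, and use the lower density bound. Since all the vectors $\nu(y)$ are close to $\nu$, we find $|\nu(y)-\nu(z)|\le C(|y-z|/r_0)^{1/4}$.

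Let $y,z\in K\cap B_{\kappa r_0/2}$ be distinct, and choose $j$ with $\kappa r_{j+1}\le|y-z|<\kappa r_j$. By Lemma~\ref{l:flat},
\[
|\langle z-y,\nu\rangle|\le\gamma r_j+C\eps^{1/2}|y-z|\le\tfrac1{10}|y-z| .
\]
Thus $K\cap B_{\kappa r_0/2}$ is contained in a Lipschitz graph over $\nu^\perp$.

Let $\pi$ be the orthogonal projection onto $\nu^\perp$. We claim that the compact set $\pi(K\cap\overline B_{\kappa r_0/3})$ contains every $p\in\nu^\perp$ with $|p|<\kappa r_0/8$. If not, let $\pi(y)$ be a point of this set nearest to $p$. Then $|\pi(y)|\le2|p|$, so $|y|<\kappa r_0/3$. For large $j$, take the point of $y+\nu_j(y)^\perp$ whose projection is obtained by moving $\pi(y)$ a distance $\kappa r_j/2$ towards $p$. By Lemma~\ref{l:flat} there is a point of $K$ within $\gamma r_j<\kappa r_j/2$ of it. Its projection is closer to $p$ than $\pi(y)$, a contradiction.

So $K$ coincides in $B_{c_0r}$ with a Lipschitz graph over a full disk. The normal of this graph agrees a.e.\ with a $C^{1/4}$ field, and hence the graph is $C^{1,1/4}$.
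\end{proof}

\section{Strain $L^p$ estimate}

\subsection{Every ball contains a regular piece}

\begin{proposition}\label{p:porous}
There is $c_1>0$ with the following property. If $x\in K$ and $B_r(x)\subset\Omega$, then the hypotheses of Theorem~\ref{t:eps} hold for some triple $(y,s,\nu)$ with $B_s(y)\subset B_r(x)$ and $s\ge c_1r$.
\end{proposition}

\begin{proof}
Otherwise, after scaling, there are minimizers $u_k$ in $B_1$ with $0\in K_k$ for which no such triple has $s\ge1/k$. Along a subsequence, $\cH^m\res K_k\rightharpoonup\sigma$ and $|e(u_k)|^2dx\rightharpoonup\mu$. By (T1), $K_k$ converges locally in the Hausdorff sense to $K_\infty:=\operatorname{spt}\sigma\ni0$. Moreover $c\rho^m\le\sigma(B_\rho(z))\le C\rho^m$ for $z\in K_\infty$ and $B_\rho(z)\Subset B_1$. In particular $\sigma$ is comparable to $\cH^m\res K_\infty$.

Let $P_i,a_k^i,v$ be given by (T3). Put $u_k^*:=v+a_k^i$ on $P_i$, and $S:=B_1\cap\big(J_v\cup\bigcup_i\partial^*P_i\big)$. The set $S$ is rectifiable with finite measure. We have $u_k^*\in GSBD^2(B_1)$, $e(u_k^*)=e(v)$ and $J_{u_k^*}\subset S$ up to null sets.

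\smallskip
\textit{Step 1. Convergence away from the crack.} Let $B\Subset B_1\setminus K_\infty$ be a ball. By (T4) there are rigid motions $c_k$ such that $u_k-c_k$ is bounded in $H^1(B)$. If $|P_i\cap B|>0$, then $c_k-a_k^i$ is bounded in measure on $P_i\cap B$, hence bounded. This can happen for only one $i$. Therefore $B\subset P_i$ up to a null set, $v\in H^1(B)$, and $u_k-u_k^*\to0$ in $L^2(B)$.

\smallskip
\textit{Step 2. $\cH^m(K_\infty\setminus S)=0$.} Let $B=B_\rho(z)\Subset B_1$ satisfy $\mu(\partial B)=\sigma(\partial B)=0$. Given $\tau>0$, cover $K_\infty\cap\partial B$ by finitely many small open balls whose union $U\Subset B_1$ has $\cH^m(\partial U)\le\tau$. For small $t$, the shell $T:=\overline B\setminus B_{\rho-t}(z)$ satisfies $T\cap K_\infty\subset U$.

Let $\chi\in C_c^\infty(B;[0,1])$ equal $1$ on $B_{\rho-t}(z)$. Compare $u_k$ with the map which is $0$ in $U$ and $\chi u_k^*+(1-\chi)u_k$ elsewhere. For large $k$ we get
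\[
c\,\cH^m(K_k\cap B)\le\cH^m(S\cap B)+\int_B|e(v)|^2+\tau+\int_T|e(u_k)|^2+\|\nabla\chi\|_\infty^2\int_{T\setminus U}|u_k-u_k^*|^2 .
\]
Let $k\to\infty$, using Step 1, then $t\to0$, and then $\tau\to0$. This yields
\[
c\,\sigma(B_\rho(z))\le\cH^m(S\cap B_\rho(z))+\int_{B_\rho(z)}|e(v)|^2
\]
for all but countably many $\rho$. At $\cH^m$-a.e.\ $z\notin S$ the right side is $o(\rho^m)$. The lower bound for $\sigma$ proves the claim.

\smallskip
\textit{Step 3. Choice of the triple.} Fix a norm on the rigid motions. Along a diagonal subsequence, $(a_k^i-a_k^j)/\|a_k^i-a_k^j\|$ converges to a nonzero rigid motion $b^{ij}$, for all $i\ne j$. A nonzero skew-symmetric matrix has rank at least $2$, so the zero set of $b^{ij}$ is $\cH^m$-null.

By Step 2, the density bounds and the structure of Caccioppoli partitions \cite[Theorem 4.17]{AFP}, we can choose $z\in K_\infty\cap B_{1/4}$ outside all these zero sets, together with a unit vector $\nu$, such that
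\[
\sup\{|\langle y-z,\nu\rangle|:y\in K_\infty\cap B_s(z)\}=o(s)
\]
and one of the following holds:
\begin{itemize}
\item[(1)] $z\in\partial^*P_i\cap\partial^*P_j$ with normal $\nu$, for some $i\ne j$;
\item[(2)] $z$ is a point of density one for some $P_i$, and a jump point of $v$ with normal $\nu$ and traces $v^+\ne v^-$.
\end{itemize}
Take $y_k\in K_k$ with $y_k\to z$. For each small fixed $s$, we have $\bh(y_k,s,\nu)\le\eps_0$ for large $k$. By Step 1, each of the balls $B_{s/3}(z\pm\frac s2\nu)$ lies in a single piece of the partition.

In case (1) the two pieces are $P_i$ and $P_j$. The two rigid motions which define $\bj(y_k,s,\nu)$ differ from $a_k^i$ and $a_k^j$ by bounded amounts. Since $b^{ij}$ does not vanish on $\overline B_{2s}(z)$ for small $s$, we get $\bj(y_k,s,\nu)\to\infty$.

In case (2) both pieces are $P_i$. Let $a_s^\pm$ be the projections of $v$ onto the rigid motions in $D_s^\pm:=B_{s/4}(z\pm\frac s2\nu)$. By Step 1,
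\[
\bj(y_k,s,\nu)\to s^{-1/2}\min_{\overline B_s(z)}|a_s^+-a_s^-| .
\]
By \eqref{e:korn}, the mean of $|v-a_s^\pm|^2$ on $D_s^\pm$ is at most $Cs$. As $s\to0$, the maps $v(z+s\,\cdot)$ converge in measure to $v^\pm$ on the rescaled balls. Hence the affine maps $a_s^\pm(z+s\,\cdot)$ converge to $v^\pm$ locally uniformly. So the limit above exceeds $\eps_0^{-1}$ if $s$ is small.

In both cases $(y_k,s,\nu)$ satisfies the hypotheses of Theorem~\ref{t:eps} for a fixed $s>0$ and all large $k$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:Lp}}
For $0<r\le1$, call $y\in K$ \emph{$r$-regular} if $y\notin\Sing(u)$ and $\int_{B_s(y)}|e(u)|^2\le s^m(s/r)^{1/2}$ for all $s\le r$. Let $\Sigma_r$ be the set of points of $K\cap B_1$ which are not $r$-regular. It increases with $r$ and contains $\Sing(u)\cap B_1$.

\smallskip
\textit{Step 1. Size of $\Sigma_r$.} Let $c_2:=c_0c_1$, which we may assume to be less than $1$. By Proposition~\ref{p:porous} and Theorem~\ref{t:eps}, if $x\in K\cap B_1$ and $r/c_2\le t\le1$, then $B_t(x)$ contains a ball of radius $c_2t$ which is centered on $K$ and misses $\Sigma_r$. Set
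\[
V(t):=\cH^m(\{y\in K:\dist(y,\Sigma_r)<t\}).
\]
Take a maximal disjoint family of $n$ balls of radius $t$ centered on $\Sigma_r$. By (T1), $V(t)\le Cnt^m$. Each of these balls contains a ball of radius $c_2t/2$, centered on $K$, whose distance from $\Sigma_r$ is at least $c_2t/2$. Hence
\[
V(t)-V(c_2t/2)\ge cnt^m\ge cV(t).
\]
Iterating, we obtain $V(r)\le Cr^\delta$ for some $\delta\in(0,\frac12]$.

For $d\le r$, a disjoint family of balls of radius $d$ centered on $\Sigma_r$ has at most $CV(r)d^{-m}$ elements. Therefore
\begin{equation}\label{e:vol}
|\{x:\dist(x,\Sigma_r)<d\}|\le Cd\,r^\delta\qquad\text{for }d\le r\le1 .
\end{equation}
The case $d=r$ is the second estimate of the theorem.

\smallskip
\textit{Step 2. Integrability.} Interior estimates and (T1) give
\[
|e(u)(x)|^2\le Ct^{-N}\int_{B_t(x)}|e(u)|^2\le C/t\qquad\text{for }x\in B_{1/2},\ 0<t\le\min\{\dist(x,K),1\}.
\]
In particular $e(u)$ is bounded where $\dist(\cdot,K)\geq\frac14$. For dyadic $d\le\frac14$ let
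\[
A_d:=\{x\in B_{1/2}:d/2\le\dist(x,K)<d\}.
\]
For $x\in A_d$ let $r(x)$ be the largest dyadic $r\in[2d,1]$ such that all points of $K$ nearest to $x$ are $r$-regular. If there is no such $r$, set $r(x)=d$. In either case
\[
|e(u)(x)|^2\le C\big(d\,r(x)\big)^{-1/2}.
\]
If $r(x)=r<1$, then $x$ is within distance $d$ of $\Sigma_{2r}$. So \eqref{e:vol} gives $|\{x\in A_d:r(x)=r\}|\le Cd\,r^\delta$. For $r=1$ the same bound follows from (T1).

Let $p:=1+\delta/2$. Since $\delta<p/2$, summing over the dyadic $r\in[d,1]$ gives
\[
\int_{A_d}|e(u)|^{2p}\le C\sum_r d^{1-p/2}\,r^{\delta-p/2}\le Cd^{1+\delta-p}=Cd^{\delta/2}.
\]
Summing over $d$, we conclude that $\int_{B_{1/2}}|e(u)|^{2+\delta}\le C$. \qed

\end{document}
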